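# The spectral gap of the preferential attachment graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider simple random walk on the preferential attachment graph with $m\ge2$ edges per vertex. We prove that its second largest and smallest eigenvalues converge in probability to $\pm2\sqrt m/(m+1)$. This is an analogue of Friedman's theorem for the Barabási–Albert model. It implies the conjecture of Prokhorenkova, Prałat and Raigorodskii that the modularity of this graph is $\Theta(m^{-1/2})$.

## 1. Introduction

We use the Bollobás–Riordan model [2]. In $G_1^t$, vertex $t$ sends one edge to $s<t$ with probability $\deg(s)/(2t-1)$, and to itself with probability $1/(2t-1)$. The multigraph $G=G_m^n$ is obtained from $G_1^{mn}$ by merging consecutive groups of $m$ vertices.

Let $A$ be its adjacency matrix, with loops counted twice, and let $D$ be its degree matrix. Let $1=\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $D^{-1}A$. Throughout, $m\ge2$ is fixed, and "whp" means with probability tending to one as $n\to\infty$.

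### Previous results

Mihail, Papadimitriou and Saberi [11] proved, for a close variant of this model, that the conductance and hence $1-\lambda_2$ are bounded away from zero. McDiarmid, Rybarczyk, Skerman and Sulkowska [10] showed that the edge expansion of $G$ is whp at least $0.03418m$. For loopless variants, Sly and Yang [14] proved that $\max_{i\ge2}|\lambda_i|\le1-c(m)$ for some $c(m)>0$, and Kharouf [9] proved that the empirical spectral measure converges. These results do not identify the spectral gap.

The *modularity* of $G$ is
$$\operatorname{mod}(G)=\max_{\mathcal A}\sum_{S\in\mathcal A}\left(\frac{e(S)}{e(G)}-\frac{\operatorname{vol}(S)^2}{\operatorname{vol}(G)^2}\right),$$
where $\mathcal A$ ranges over vertex partitions. Prokhorenkova, Prałat and Raigorodskii [12] proved that whp $\operatorname{mod}(G)=\Omega(m^{-1/2})$, and conjectured that this is the true order. The best upper bounds were $O(\sqrt{\log m/m})$, due to Rybarczyk and Sulkowska [13], and $0.92383$ for all $m\ge2$ [10]. Both papers leave the conjecture open.

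### New results

Put
$$\rho=\frac{2\sqrt m}{m+1}.$$

**Theorem 1.** *For every $m\ge2$, $\lambda_2\to\rho$ and $\lambda_n\to-\rho$ in probability.*

The number $\rho$ is the spectral radius of the walk on the $(m+1)$-regular tree. Thus $G$ has the same limiting gap as a random $(m+1)$-regular graph [7], although its minimum degree is $m$ and its average degree is $2m$. By contrast, in bounded-degree configuration models the edge of the limiting spectrum is determined by the minimum degree [6].

**Corollary 2.** *For every $m\ge2$ and $\varepsilon>0$, whp:*

1. *$\operatorname{mod}(G)\le\rho+\varepsilon$. Hence $\operatorname{mod}(G)=\Theta(m^{-1/2})$.*
2. *Every vertex set $S$ with $|S|\le n/2$ satisfies $e(S,S^c)\ge\frac34(1-\rho-\varepsilon)m|S|$.*

Part 1 improves both earlier bounds for every $m\ge3$. Part 2 improves the bound $0.03418m$ for every $m\ge2$.

### Method

Our use of two rounds of exposure has a parallel in the work of Frieze, Pérez-Giménez, Prałat and Reiniger [8] on Hamilton cycles. The law of $G$ has a product form in the degrees, so an edge remains random after conditioning on the future of the process. This permits a two-round exposure despite the dependence between edges.

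We expose the final degrees first and the edges second. We prove a bound on centred moments of many edges (Lemma 4). We then dominate the spectral problem by a weighted non-backtracking one, in the spirit of the Ihara–Bass formulas in [1, 4], and apply the tangle-free trace method of [3, 5, 7]. The main new ingredient is a choice of weights that is sharp at $\rho$, permits splitting the hubs, and excludes outlying eigenvalues caused by vertex ages.

**Notation.** Constants $C$ depend only on $m$. We write $n_-(\cdot)$ for the number of negative eigenvalues, $\preceq$ for the semidefinite order, and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. The *Schur test* says that the squared operator norm is at most the largest absolute row sum times the largest absolute column sum.

## 2. Two rounds of exposure

Let $N=mn$. We use the following representation from [2]. Take a uniformly random perfect matching of the *points* $1,\dots,2N$, and call its edges *chords*. Let $L$ and $R$ be the sets of left and right endpoints of chords. Cut $[2N]$ after every $m$-th right point, and contract each of the resulting $n$ intervals to a vertex. This multigraph has the law of $G$.

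Each vertex $v$ has $m$ right points and some number $k_v\ge0$ of left points. Let $M$ be the symmetric permutation matrix of the matching, and let $F$ be the point–vertex incidence matrix. Then
$$A=F^{\mathsf T}MF,\qquad D=F^{\mathsf T}F.$$

The first round reveals the *word* $(L,R)$, or equivalently the degree sequence of $G_1^N$. Let $h(i)=|L\cap[i]|-|R\cap[i]|$ be the number of chords with exactly one end in $[i]$. For $j\in R$, put $h_j=h(j-1)$.

Given the word, the matching is generated as follows. Scan from left to right, and match each $j\in R$ to a uniform one of the $h_j$ earlier left points that are still unmatched. This gives every compatible matching the same probability.

Put $N_0=\lfloor N^{2/5}\rfloor$, $\eta=N^{-1/10}$ and $i^*=\min(i,2N-i)$. For $0<x<1$, let
$$\pi_x(k)=\binom{m+k-1}{k}x^m(1-x)^k$$
be the negative binomial law.

**Lemma 3.** *(i) Whp the first $N_0$ points lie in $L$, the last $N_0$ lie in $R$, and*
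$$\left|h(i)-\frac{i(2N-i)}{2N}\right|\le2(i^*)^{2/3}\qquad\text{whenever }i^*\ge N_0.$$

*(ii) For words satisfying (i) and fixed $b<1$,*
$$\sum_{j\in R,\ j\le2Nb}\frac1{h_j}=\log\frac1{1-b}+o(1).$$

*(iii) Fix $k\ge0$ and $0\le a<b\le1$. The number of vertices $v\subset(2Na,2Nb]$ with $k_v=k$, divided by $2N$, converges in probability to $\int_a^b\frac xm\pi_x(k)\,dx$.*

*Proof.* (i) The expected number of chords inside the first or the last $N_0$ points is $O(N_0^2/N)=o(1)$. Also $\mathbb Eh(i)=i(2N-i)/(2N-1)$. Expose the partners of the $i^*$ points on the shorter side one at a time. Switching two chords changes $h(i)$ by at most two. Azuma's inequality therefore bounds the probability of a deviation $(i^*)^{2/3}$ by $2\exp(-(i^*)^{1/3}/8)$. Take a union bound.

(ii) For $i\ge N_0$,
$$|R\cap[i]|=\frac{i-h(i)}2=\frac{i^2}{4N}+O(i^{2/3}).\tag{1}$$
Moreover $h_j=(1+o(1))j(1-j/2N)$ uniformly in the sum. Summation by parts gives $\int_0^b dx/(1-x)+o(1)$.

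(iii) Given the word up to $i$, the next point lies in $R$ with probability $h(i)/(2N-i)$. Fix $\delta>0$ and let $\delta n\le v\le(1-\delta)n$. Suppose the estimate in (i) holds at the last point $i$ of vertex $v-1$. Then $i/2N=\sqrt{v/n}+o(1)$, and the conditional probability that $k_v=k$ is $\pi_{\sqrt{v/n}}(k)+o(1)$. Apply the law of large numbers for bounded martingale differences, substitute $x=\sqrt{v/n}$, and let $\delta\to0$. ∎

From now on we consider only words satisfying (i). Unless a statement concerns the word itself, $\mathbb P$ and $\mathbb E$ are conditional on the word, and estimates are uniform over such words.

A *pair* is a set $e=\{i,j\}$ with $i\in L$, $j\in R$ and $i<j$. Write $M_e=M_{ij}$ and $p_e=\mathbb EM_e$. Put
$$\bar M=\mathbb EM,\qquad X=M-\bar M.$$
The matrix $\bar M$ is symmetric and stochastic.

Let $R'$ be $R$ without its last $N_0$ points. For $j\in R'$ we have $h_j\ge(j-1)^*/3\ge N_0/3$. The last $N_0$ points are matched to the remaining left points by a uniform bijection. Since $\bar M_{ij}\le1/h_j$ for $j\in R$, it follows that
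$$\max_e p_e\le\eta,\qquad\sum_{j\in R'}h_j^{-2}\le\frac C{N_0},\qquad\|\bar M\|_{\rm HS}^2\le2\sum_{j\in R}h_j^{-1}\le C\log N.\tag{2}$$

**Lemma 4.** *Let $\mathcal F$ be a set of at most $\log^2N$ pairs, with integer multiplicities $\mu_e\ge1$. Among the pairs of multiplicity one, suppose that $a$ are disjoint from all other pairs of $\mathcal F$ and that $a'$ are not. Then, for large $N$,*
$$\left|\mathbb E\prod_{e\in\mathcal F}X_e^{\mu_e}\right|\le4\cdot2^{a'}\eta^a\prod_{e\in\mathcal F}p_e.$$
*If the pairs of $\mathcal F$ are disjoint, then $\mathbb E\prod_{e\in\mathcal F}M_e=(1+o(1))\prod_{e\in\mathcal F}p_e$.*

*Proof.* For $z\in\mathbb C^{\mathcal F}$ and $l\in R'$, define three linear forms:

- $b_l(z)$ is the sum of $z_e$ over pairs with right end $l$;
- $c_l(z)$ is the sum over pairs $\{i,j\}$ with $i<l<j$;
- $c(z)$ is the sum over pairs with right end in $R\setminus R'$.

Let $S\subset\mathcal F$ consist of disjoint pairs, and take $z=1_S$. The sequential construction gives
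$$\mathbb E\prod_{e\in S}M_e=\frac{(N_0-c)!}{N_0!}\prod_{l\in R'}h_l^{-b_l}\left(1-\frac{c_l}{h_l}\right)^{1-b_l}.$$
Comparing with the same formula for singletons, we see that this equals $e^{\Psi(1_S)}\prod_{e\in S}p_e$, where
$$\Psi(z)=\sum_{l\in R'}\left[(1-b_l)\log\Big(1-\frac{c_l}{h_l}\Big)-c_l\log\Big(1-\frac1{h_l}\Big)\right]+\log\frac{N_0^{\,c}\,\Gamma(N_0-c+1)}{\Gamma(N_0+1)}.$$

On the polydisc $|z_e|\le2/\eta$, each of $|c_l|$, $|c|$ and $\sum_l|b_l|$ is at most $\xi=2\eta^{-1}\log^2N$. Hence $\Psi$ is analytic there. Taylor's formula and (2) give $|\Psi|\le C\xi^2/N_0=o(1)$. This proves the second assertion.

Let $\mathcal I$ be the set of the $a$ isolated pairs of multiplicity one. For $e\notin\mathcal I$, write $X_e^{\mu_e}=r_eM_e+(-p_e)^{\mu_e}$, where $|r_e|\le1$. Expanding produces the expectations
$$\mathbb E\prod_{e\in S}M_e\prod_{e\in\mathcal I}(M_e-p_e),\qquad S\subset\mathcal F\setminus\mathcal I.$$
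Such an expectation vanishes unless the pairs of $S$ are disjoint. If they are, it equals $\prod_{e\in S\cup\mathcal I}p_e$ times the mixed finite difference of $e^\Psi$, from $0$ to $1$, in the coordinates of $\mathcal I$. This difference is an average of the corresponding mixed derivative. By Cauchy's estimate, its modulus is at most $2\eta^a$.

Summing over $S$ gives the bound
$$2\eta^a\prod_{e\in\mathcal I}p_e\prod_{e\notin\mathcal I}(p_e+p_e^{\mu_e}).$$
The first assertion follows because $(1+\eta)^{\log^2N}\le2$. ∎

## 3. The lower bound

Fix $d\ge1$. Choose $d+1$ disjoint intervals of length $\Theta(N)$ in $[N/2,3N/2]$, numbered $0,\dots,d$ from right to left. Let $V_t$ be the set of vertices $v$ contained in interval $t$ with $k_v=1$. By Lemma 3(iii), whp each $V_t$ has size $\Theta(N)$. Fix such a word.

A *candidate* is a set of pairs forming a complete $m$-ary tree of depth $d$ whose level $t$ lies in $V_t$. The $m$ right points of each non-leaf are paired with the left points of its $m$ children. By Lemma 3(i) and (ii), every pair $\{i,j\}$ involved has probability
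$$h_j^{-1}\prod_{l\in R,\ i<l<j}(1-1/h_l)=\Theta(1/N).$$
By Lemma 4, the number $Z$ of candidates that occur has mean $\Theta(N)$.

An occurring candidate is determined by any one of its vertices. Thus distinct candidates that share a vertex cannot both occur. Lemma 4 now gives $\mathbb EZ^2\le\mathbb EZ+(1+o(1))(\mathbb EZ)^2$, so whp $Z\ge2$.

Two occurring candidates induce a forest with two components. Indeed, an additional edge would have its left point in a root. Its right point would then also lie in a root, but all right points of the roots are already used.

All vertices of this forest have degree $m+1$ in $G$. Each tree has adjacency eigenvalues $\pm2\sqrt m\cos\frac\pi{d+2}$, with eigenvectors constant on levels. Interlacing for $D^{-1/2}AD^{-1/2}$ shows that whp
$$\lambda_2\ge\rho\cos\frac\pi{d+2},\qquad\lambda_n\le-\rho\cos\frac\pi{d+2}.\tag{3}$$

## 4. Reduction to non-backtracking weights

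Define
$$\theta=\frac{m-1}{m+1},\qquad w(k)=\frac{\sqrt m}{m+(k-1)\theta},$$
$$\alpha=w(1)=\frac1{\sqrt m},\qquad\beta=w(0)=\frac{\sqrt m(m+1)}{m^2+1}.$$
Then $\alpha<\beta<1$, and
$$\rho(m+k)-m\alpha-k\beta=\frac{1-\alpha\beta}{w(k)}.\tag{4}$$
To check (4), note that both sides equal $\sqrt m-\beta$ at $k=1$, and both are affine in $k$ with slope $\sqrt m(m-1)^2/((m+1)(m^2+1))$.

Put $K=\lceil\log N\rceil$ and $\tau=(m-1)\beta^2$. Let $\varphi$ equal $1$ on $R$ and $\tau$ on $L$.

**Lemma 5.** *For large $N$, the word determines a partition of each vertex into blocks of at most $3K$ points, and a symmetric $2N\times2N$ matrix $W$, with the following properties.*

*(a) $W_{ij}=0$ unless $i,j$ are distinct points of one block. Also $|W_{ij}|\le1$ and $\sum_j|W_{ij}|\le C$.*

*(b) If one of $i,j$ lies in $L$ and the other in $R$, then $\sum_lW_{jl}^2\,\varphi(l)\le\varphi(i)$.*

*(c) Let $v$ have $k\le2K$ left points. If $f$ equals $a$ on the right points of $v$, $b$ on its left points, and zero elsewhere, then*
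$$\langle f,Wf\rangle=w(k)(ma+kb)^2-\beta ma^2-\alpha kb^2.$$

*(d) For $\sigma=\pm1$ and $\sqrt{\alpha\beta}<s<1$,*
$$\#\{i:\sigma\lambda_i>\rho/s\}\le n_-(\sigma M-sW)-N.$$

*Proof.* **Step 1: inertia.** Let $\Lambda$ be diagonal with entries $\beta$ on $R$ and $\alpha$ on $L$. Let $\Lambda'$ have these two values exchanged. Put $E=\Lambda'-\sigma sM$. Since $\Lambda'M=M\Lambda$,
$$-E^{-1}=\frac{\Lambda+\sigma sM}{s^2-\alpha\beta}.$$
This matrix has $N$ negative eigenvalues, one for each chord.

Let $Z=\rho D-F^{\mathsf T}\Lambda'F$. By (4), $Z$ is diagonal with positive entries $(1-\alpha\beta)/w(k_v)$. Moreover $\rho D-\sigma sA=Z+F^{\mathsf T}EF$. Taking the two Schur complements of
$$\begin{pmatrix}Z&F^{\mathsf T}\\F&-E^{-1}\end{pmatrix}$$
gives
$$N+n_-(\rho D-\sigma sA)=n_-\Big(\sigma M+s^{-1}\Lambda-(s-\alpha\beta/s)FZ^{-1}F^{\mathsf T}\Big).$$
The matrix on the right dominates $\sigma M-sW^\circ$, where $W^\circ=(1-\alpha\beta)FZ^{-1}F^{\mathsf T}-\Lambda$. Hence (d) holds for every $W\succeq W^\circ$. Note that
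$$\langle f,W^\circ f\rangle=\sum_vw(k_v)\Big(\sum_{i\in v}f_i\Big)^2-\langle f,\Lambda f\rangle.$$

**Step 2: splitting hubs.** A vertex with $k_v\le2K$ is a single block. Otherwise, divide its left points into groups with sizes in $[K,2K]$, and add all its right points to one group.

Consider a block $B$ with $k$ left points. Put $w_B=w(k)$ if it contains the right points, and $w_B=\sqrt m/(\theta k)$ otherwise. Then $\sum_{B\subset v}1/w_B=1/w(k_v)$. By Cauchy–Schwarz,
$$\langle f,W^\circ f\rangle\le\sum_Bw_B\Big(\sum_{i\in B}f_i\Big)^2-\langle f,\Lambda f\rangle.\tag{5}$$

**Step 3: removing the diagonal.** For large $N$ we have $w_B\le\beta$, and $w_B\le\alpha$ whenever $B$ has a left point. Add to the right side of (5) the following forms for each block $B$:
$$\frac{\beta-w_B}{m-1}\sum_{\{i,j\}\subset B\cap R}(f_i-f_j)^2\qquad\text{and, if }k\ge2,\qquad\frac{\alpha-w_B}{k-1}\sum_{\{i,j\}\subset B\cap L}(f_i-f_j)^2.$$
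Let $W$ be the matrix of the resulting form. The added forms are nonnegative and vanish on the vectors in (c). Thus (c) and (d) hold.

The diagonal of $W$ vanishes; for $k=1$ this uses $w(1)=\alpha$. The other entries in a block are
$$W_{RL}=w_B,\qquad W_{RR}=\frac{mw_B-\beta}{m-1},\qquad W_{LL}=\frac{kw_B-\alpha}{k-1}.$$
Their moduli are at most $\beta$, and $kw_B\le\sqrt m/\theta$. This gives (a).

**Step 4: proof of (b).** In a block without right points, the sum in (b) is $O(1/K)$. For any other block, put $\zeta=m+(k-1)\theta$.

If $j\in L$, we have $W_{LL}=(m-\theta)/(\sqrt m\,\zeta)$ for $k\ge2$, and $\tau=m(m-1)/(m-\theta)^2$. So the sum in (b) equals
$$\frac{m^2+(k-1)(m-1)}{\zeta^2}.$$
This is at most $1$, because $2m\theta\ge m-1$.

If $j\in R$, put $c=w(k)/\beta\in(0,1]$. The sum in (b), divided by $\tau$, equals
$$\left(\frac{mc-1}{m-1}\right)^2+\frac{mc(1-c)}{\theta(m-\theta)}.$$
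Since $\theta(m-\theta)\ge(m-1)/2$, the second term is at most
$$\frac{2mc(1-c)}{m-1}\le\frac{m(1-c)(mc+m-2)}{(m-1)^2}=1-\left(\frac{mc-1}{m-1}\right)^2.$$
This proves (b). ∎

## 5. The mean operator

The matrix $\bar M$ reflects the order of arrival and has many non-negligible eigenvalues. This section shows that, for the weights $W$, only the constant direction matters.

For $0<x<1$, put $y=1-x$ and
$$Q_x(a,b)=\frac xm\sum_k\pi_x(k)\,w(k)(ma+kb)^2-\beta xa^2-\alpha yb^2.$$

**Lemma 6.** *There is $\kappa=\kappa(m)>0$ such that $Q_x(a,b)\le\kappa(xa+yb)^2$ for all $x,a,b$.*

*Proof.* In this proof, expectations refer to $k\sim\pi_x$. Its mean is $\mu=my/x$ and its variance is $\mu/x$. Write $w(k)=\alpha(r+1)/(k+r)$, where $r=m/\theta-1\ge m$, and put $\nu=\mu+r$. By Cauchy–Schwarz,
$$1-r\,\mathbb E\frac1{k+r}=\mathbb E\frac k{k+r}\ge\frac{\mu^2}{\mathbb E[k(k+r)]}=\frac\mu{\nu+1/x}.$$
Therefore
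$$\mathbb E\frac{(k-\mu)^2}{k+r}=\nu^2\,\mathbb E\frac1{k+r}-\nu\le\frac\mu x\cdot\frac\nu{r(\nu+1/x)}\le\frac{\mu/x}{r+1}.$$
The last step uses $\nu\le r/x$, which is equivalent to $m\le r$. With $S=x(\mu-k)$, we obtain $\mathbb E[w(k)S^2]\le\alpha my$.

Substitute $a=u+yg$ and $b=u-xg$. Then $u=xa+yb$ and $ma+kb=(m+k)u+Sg$. Write $Q_x=c_1u^2+2c_2ug+c_3g^2$. We have $w(k)(m+k)\le C$, $\mathbb E(m+k)=m/x$ and $\mathbb E|S|\le2my$. Hence $c_1\le C$, and
$$|c_2|=\left|\frac xm\mathbb E[w(k)(m+k)S]-(\beta-\alpha)xy\right|\le Cxy,$$
$$c_3\le\alpha xy-\beta xy^2-\alpha x^2y=-(\beta-\alpha)xy^2.$$
Maximising over $g$ gives $Q_x\le(c_1+c_2^2/|c_3|)u^2\le Cu^2$. ∎

Let $J$ be a large fixed perfect square. Divide $[2N]$ into $J$ consecutive intervals of length $2N/J+O(1)$. Let $\Pi$ be the orthogonal projection onto vectors constant on each interval $I$. Let $T$ be the orthogonal projection onto vectors constant on each of the $2J$ sets $I\cap L$ and $I\cap R$. Let $\mathbf u$ be the constant unit vector.

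**Lemma 7.** *Whp the word satisfies*
$$TWT\preceq\kappa\Pi+\frac\kappa JT,\qquad\|\Pi\bar M\Pi-\mathbf u\mathbf u^{\mathsf T}\|\le\frac1J,\qquad\|\bar M-T\bar MT\|\le8J^{-1/4}.$$

*Proof.* **First estimate.** Let $f$ take the fixed values $a_t$ and $b_t$ on the right and left points of interval $t$. Lemmas 3(iii) and 5(c) give
$$\frac{\langle f,Wf\rangle}{2N}\longrightarrow\sum_t\int_{(t-1)/J}^{t/J}Q_x(a_t,b_t)\,dx$$
in probability. To justify the sum over $k$, note that $\sum_k(m+k)\frac xm\pi_x(k)=1$. Thus vertices with $k_v>k_0$ contain a fraction of the points that tends to zero as $k_0\to\infty$. Their contribution is negligible by Lemma 5(a). At most $J$ other vertices cross an interval boundary.

Put $x_t=(t-\frac12)/J$ and $y_t=1-x_t$. By (1),
$$\frac{\|f\|^2}{2N}\to\frac1J\sum_t(x_ta_t^2+y_tb_t^2),\qquad\frac{\|\Pi f\|^2}{2N}\to\frac1J\sum_t(x_ta_t+y_tb_t)^2.$$
By Lemma 6, the $t$-th integral is at most
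$$\frac\kappa J\left[(x_ta_t+y_tb_t)^2+\frac{(a_t-b_t)^2}{12J^2}\right].$$
Also $x_ta_t^2+y_tb_t^2\ge x_ty_t(a_t-b_t)^2\ge(a_t-b_t)^2/(4J)$. So the limiting forms satisfy the first estimate with $\kappa/(3J)$ in place of $\kappa/J$. The estimate follows because the dimension $2J$ is fixed.

**Second estimate.** Before conditioning on the word, Azuma's inequality shows that $\langle1_I,M1_{I'}\rangle/2N\to J^{-2}$ in $L^1$ for any two of the intervals. Conditional expectation preserves this convergence.

**Third estimate.** Put $\varepsilon=J^{-1/2}$. Let $P$ be the submatrix of $\bar M$ with rows in $R$ and columns in $L$, and let $T_L$ be the restriction of $T$ to $L$. We bound $P(I-T_L)$ by splitting its columns at $2N(1-\varepsilon)$, which is an interval boundary.

By Lemma 3(ii), any given left point is matched into the first $2N\varepsilon$ points with probability at most $2\varepsilon$. The uniform matching is invariant under reflection. So whp the word is also such that any given right point is matched into the last $2N\varepsilon$ points with probability at most $2\varepsilon$. By the Schur test, the late columns contribute norm at most $\sqrt{2\varepsilon}$.

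Now let $i<i'$ be left points in the same early interval $I_t$. If $i$ is still unmatched when the scan reaches $i'$, then its partner has the same law as the partner of $i'$. Hence columns $i$ and $i'$ of $P$ are at $\ell^1$ distance at most
$$2\sum_{j\in R\cap I_t}\frac1{h_j}\le\frac3{\varepsilon J}=3\varepsilon.$$
So the early columns of $P(I-T_L)$ have $\ell^1$ norm at most $3\varepsilon$. Its rows have $\ell^1$ norm at most $2$. The early columns therefore contribute norm at most $\sqrt{6\varepsilon}$.

Thus $\|P(I-T_L)\|\le4\sqrt\varepsilon$. By reflection, the other off-diagonal block of $\bar M(I-T)$ satisfies the same bound whp. Finally, $\|\bar M-T\bar MT\|\le2\|\bar M(I-T)\|$. ∎

Put $\kappa_+=0$ and $\kappa_-=\kappa$. For each sign $\sigma$, define
$$\Gamma_\sigma=\kappa(\Pi-\mathbf u\mathbf u^{\mathsf T})+\kappa_\sigma\mathbf u\mathbf u^{\mathsf T},\qquad Y_\sigma=\Gamma_\sigma+\frac\kappa JT-TWT,$$
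$$W_\sigma=W+Y_\sigma,\qquad B_\sigma=\bar MW_\sigma.$$
These matrices depend only on the word, and their norms are bounded independently of $J$. Also $Y_\sigma=TY_\sigma T$.

**Lemma 8.** *If $J$ is large enough, whp the word satisfies*
$$W\preceq W_-=W_++\kappa\mathbf u\mathbf u^{\mathsf T},\qquad\|B_\sigma^4-\kappa_\sigma B_\sigma^3\|\le\tfrac12\quad(\sigma=\pm).$$

*Proof.* The first assertion is immediate from Lemma 7. Write $\approx$ for equality up to an error of norm $O(J^{-1/4})$. Lemma 7 gives, for $j\le4$,
$$B_\sigma^j\approx(\bar M\Gamma_\sigma)^{j-1}\bar MW_\sigma,\qquad\Gamma_\sigma\bar M\Gamma_\sigma\approx\kappa_\sigma^2\mathbf u\mathbf u^{\mathsf T}.$$
Since $\bar M\mathbf u=\mathbf u$ and $\Gamma_\sigma\mathbf u=\kappa_\sigma\mathbf u$, we obtain $B_\sigma^3\approx\kappa_\sigma^2\mathbf u\mathbf u^{\mathsf T}W_\sigma$ and $B_\sigma^4\approx\kappa_\sigma^3\mathbf u\mathbf u^{\mathsf T}W_\sigma$. ∎

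Fix such a $J$ from now on.

## 6. Fluctuations

A *path* of length $t$ is a sequence $\gamma=(i_1,j_1,\dots,i_t,j_t)$ in which each $\{i_r,j_r\}$ is a pair, and $j_r,i_{r+1}$ are distinct points of one block. Its multigraph has the visited blocks as vertices and the distinct pairs used as edges. The path is a non-backtracking walk in this multigraph. It is *tangle-free* if the multigraph has at most one cycle, where loops and double edges count as cycles.

Define the symmetric matrix
$$\Delta_t(i,j)=\sum_{\substack{\gamma\text{ tangle-free}\\i_1=i,\ j_t=j}}\ \prod_{r=1}^tX_{i_rj_r}\prod_{r=1}^{t-1}W_{j_ri_{r+1}}.$$
Then $\Delta_1=X$. Put $\mathcal R_t=\Delta_tWX-\Delta_{t+1}$. This is a sum of the same form over certain paths of length $t+1$ that are not tangle-free.

Let $\ell=\lfloor(\log N)^{2/3}\rfloor$. Note that $(\log N)^{O(\ell)}=N^{o(1)}$.

**Proposition 9.** *The following hold uniformly in $t$.*

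*(a) Whp $\|\Delta_t\|\le\exp(C\sqrt{\log N})$ for all $1\le t\le\ell$.*

*(b) $\mathbb E\|\mathcal R_t\|_{\rm HS}^2\le\eta N^{o(1)}$ for $1\le t<\ell$.*

*(c) If $U,V$ are matrices determined by the word and $1\le t\le\ell$, then*
$$\mathbb E\|U\Delta_tV\|_{\rm HS}^2\le\eta N^{o(1)}\|U\|_{\rm HS}^2\|V\|_{\rm HS}^2.$$

*Proof of (a).* Let $q=\lfloor\sqrt{\log N}\rfloor$. Expand $\mathbb E\operatorname{tr}\Delta_t^{2q}$ as a sum over cyclic sequences of $2q$ tangle-free paths. Their union is a connected multigraph $H$ with at most $2q\ell\le\log^2N$ edges. Let $g=|E(H)|-|V(H)|+1$.

Call a vertex of $H$ *special* if it contains an endpoint of one of the paths or has degree at least three. Every leaf contains an endpoint, so there are at most $2q$ leaves. Since $\sum_v(\deg v-2)=2g-2$, there are at most $2g+4q$ special vertices. They divide $H$ into $c\le3g+4q$ *chains*, whose interior vertices have degree two.

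A path that enters a chain traverses all of it. So all edges of a chain have the same total multiplicity $\mu$, and each interior vertex contributes one entry of $W$ to the power $\mu$. At an interior vertex the two edge-ends are distinct points. Hence only the first and last pair of a chain can share a point with another pair.

*Counting shapes.* A *shape* is the abstract multigraph $H$ together with its $2q$ walks. For given $g$, there are at most $(\log N)^{C(g+q)}$ choices for the ends and lengths of the chains and the endpoints of the walks. Each walk uses one of at most $2^c$ sets of chains.

In a connected graph with at most one cycle, at most two non-backtracking walks have given endpoints and length. Indeed, the universal cover is a finite tree, or a line with finite trees attached periodically. So at most two lifts of one vertex lie at a given distance from a fixed lift of another.

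The number of shapes with given $g$ is therefore at most
$$(\log N)^{C(g+q)}\,2^{2q(3g+4q)}.\tag{6}$$

*Summing over one shape.* Apply Lemma 4, with $a'\le2c$, and bound the entries of $W$ at special vertices by one. Consider a chain with $d$ edges and multiplicity $\mu$, and fix its first block. We sum its weight $\prod p_e\prod|W|^\mu$ over its points. There are at most $3K$ choices of the first point.

If $\mu\ge2$, then $|W_{jl}|^\mu\le W_{jl}^2$. Lemma 5(b) gives
$$\sum_{j,l}\bar M_{ij}W_{jl}^2\,\varphi(l)\le\varphi(i).$$
Iterating along the chain bounds the sum by $CK$.

If $\mu=1$, Lemma 5(a) bounds the sum by $3KC^{d-1}$. Lemma 4 supplies a further factor $\eta^{\max(d-2,0)}$, so we again obtain $CK$.

In either case, if the last block is also fixed, the sum over the last point is at most $3K\eta$ instead of one. Choose a spanning tree of the graph formed by the special vertices and chains. Sum first over the $g$ chains outside the tree, with both end blocks fixed. Then sum over the tree chains from the leaves inward. There are at most $2N$ choices of the root block. So each shape contributes at most $CN(CK^2)^c\eta^g$.

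Together with (6), this gives
$$\mathbb E\|\Delta_t\|^{2q}\le N(\log N)^{Cq}2^{8q^2}\sum_{g\ge0}\big((\log N)^C2^{6q}\eta\big)^g\le N^8.$$
Hence $\mathbb P(\|\Delta_t\|>N^{5/q})\le N^{-2}$, which proves (a).

*Proof of (b).* Expand the squared norm as a sum over two paths with common endpoints. Their union $H$ is connected, has at most $2\ell$ edges, and has at least two independent cycles. By Lemma 4, each term is at most $N^{o(1)}\prod_{e\in H}p_e$. Each $H$ arises from $N^{o(1)}$ choices of paths, and there are $N^{o(1)}$ isomorphism types.

For blocks $u,v$, put $P_{uv}=\sum_{i\in u,\,j\in v}\bar M_{ij}$. The row sums of $P$ are at most $3K$, and its entries are at most $9K^2\eta$. By (2),
$$\operatorname{tr}P\le6K\sum_{j\in R}h_j^{-1}=N^{o(1)},\qquad\|P\|_{\rm HS}\le3K\|\bar M\|_{\rm HS}=N^{o(1)}.$$
Thus $\operatorname{tr}P^r\le N^{o(1)}$ for $1\le r\le2\ell$.

For a fixed isomorphism type, the sum of $\prod_{e\in H}p_e$ is at most
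$$\sum_f\prod_{uv\in E(H)}P_{f(u)f(v)},$$
where $f$ ranges over maps from $V(H)$ to the blocks. Choose a connected spanning subgraph with exactly one cycle. At least one edge lies outside it, and we bound each such edge by $9K^2\eta$. Sum out the pendant trees using the row sums. The remaining cycle gives a trace. The total is at most $\eta N^{o(1)}$.

*Proof of (c).* It suffices to show that $\mathbb E\langle f,\Delta_tg\rangle^2\le\eta N^{o(1)}$ for unit vectors $f,g$ determined by the word. We first record two counting bounds. All paths have length $t$, and products run over distinct pairs.

First, fix a block and a set $E_0$ of at most $\ell$ pairs. Then
$$\sum_{\gamma\text{ visiting the block}}\ \prod_{e\in\gamma\setminus E_0}p_e\le(\ell+1)\big(3K(2\ell+1)\big)^\ell=N^{o(1)}.\tag{7}$$
To see this, grow the path from that block in both directions. Each step has at most $3K$ choices of exit point. It then uses either one of at most $2\ell$ old pairs, or a new pair, and the new pairs have total weight at most one.

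Second, let $S(i,j)$ be the sum of $\prod_{e\in\gamma}p_e$ over paths from $i$ to $j$. Let $S'(i,j)$ be the part coming from paths that repeat a block. Both matrices are symmetric, and $\|S\|\le N^{o(1)}$ by (7).

The first step that enters a previously visited block uses a new pair, because paths do not backtrack. That step has total weight at most $3K\ell\eta$ for each exit point. The same reasoning applies to the first step that enters either a previously visited block or the block of $j$. Using the Schur test for $S'$, we obtain
$$\|S'\|\le\eta N^{o(1)},\qquad\max_{i,j}S(i,j)\le\eta N^{o(1)}.\tag{8}$$

Now expand the second moment over paths $\gamma$ from $i$ to $j$ and $\gamma'$ from $i'$ to $j'$, and apply Lemma 4.

For paths that share a block, use $2|f_ig_jf_{i'}g_{j'}|\le f_i^2g_j^2+f_{i'}^2g_{j'}^2$. By symmetry and (7), with $E_0$ the pairs of $\gamma$, their contribution is at most
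$$N^{o(1)}\sum_{i,j}f_i^2g_j^2S(i,j)\le\eta N^{o(1)}.$$

Suppose instead that the paths share no block. Then either $\gamma$ repeats a block, or all its pairs are isolated and have multiplicity one. In the latter case Lemma 4 gives a factor $\eta$. So these terms contribute at most
$$N^{o(1)}\big\langle|f|,(S'+\eta S)|g|\big\rangle\,\big\langle|f|,S|g|\big\rangle\le\eta N^{o(1)},$$
by (8). ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Fix $s_0\in(\sqrt{\alpha\beta},1)$ and a word satisfying Lemma 8. By (2), the matrices $T$, $B_\sigma$ and $W\bar M$ have Hilbert–Schmidt norm $O(\sqrt{\log N})$. By Proposition 9 and Markov's inequality, whp the bound in Proposition 9(a) holds and
$$\|\mathcal R_t\|\le N^{-1/30},\qquad\|U\Delta_tV\|\le N^{-1/30}\tag{9}$$
for all $1\le t<\ell$, $U\in\{T,B_+,B_-\}$ and $V\in\{T,W\bar M\}$. We work on this event.

**Claim.** *For large $N$, the matrix $\sigma M-sW_\sigma$ is invertible for both signs $\sigma$ and all $s\in[0,s_0]$.*

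Put $z=\sigma s$, so that $z\kappa_\sigma\le0$. Let $\mathcal G=\sum_{t=1}^{\ell-1}z^t\Delta_t$. By the definition of $\mathcal R_t$,
$$(I+\mathcal GW)\,zX=\mathcal G+\mathcal E,\qquad\text{where }\ \mathcal E=z^\ell\Delta_\ell+\sum_{t=1}^{\ell-1}z^{t+1}\mathcal R_t.$$
Since $\sqrt{\log N}=o(\ell)$, we have $\|\mathcal G\|\le e^{o(\ell)}$. Put $\delta=s_0^{\ell/2}$. Then $\|\mathcal E\|\le\delta$, and $\|U\mathcal GV\|\le\delta$ for $U,V$ as in (9). These bounds are uniform in $s$.

Suppose that $Mf=zW_\sigma f$ for a unit vector $f$, and put $g=zB_\sigma f$. Since $M^2=I$,
$$f=zMW_\sigma f=zXW_\sigma f+g.$$
Multiplying by $I+\mathcal GW$ and cancelling $\mathcal GWf$ gives
$$f=g+\mathcal GWg+\mathcal GY_\sigma f+\mathcal EW_\sigma f.\tag{10}$$
Here $Wg=W\bar M(zW_\sigma f)$ and $Y_\sigma f=TY_\sigma f$. Applying $zB_\sigma$ and $T$ to (10) therefore yields
$$g=zB_\sigma g+O(\delta),\qquad Tf=Tg+O(\delta).$$
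Iterating the first relation, we get
$$(1-z\kappa_\sigma)g=z^4(B_\sigma^4-\kappa_\sigma B_\sigma^3)g+O(\delta).$$
Since $1-z\kappa_\sigma\ge1$, Lemma 8 implies $\|g\|=O(\delta)$. Then $\|Tf\|=O(\delta)$, and so $\|Y_\sigma f\|=O(\delta)$. Now (10) gives $\|f\|\le e^{o(\ell)}\delta=o(1)$. This contradiction proves the claim.

The matrix $\sigma M$ has exactly $N$ negative eigenvalues. By the claim and continuity in $s$, so does $\sigma M-s_0W_\sigma$. Since $W\preceq W_-=W_++\kappa\mathbf u\mathbf u^{\mathsf T}$,
$$n_-(-M-s_0W)\le N,\qquad n_-(M-s_0W)\le N+1.$$
Lemma 5(d) now shows that whp $\lambda_n\ge-\rho/s_0$ and $\lambda_2\le\rho/s_0$. Letting $s_0\uparrow1$ here and $d\to\infty$ in (3) completes the proof. ∎

### Proof of Corollary 2

For a vertex set $S$, apply the variational characterisation of $\lambda_2$ to $1_S-\operatorname{vol}(S)/2N$. This gives
$$2e(S)-\frac{\operatorname{vol}(S)^2}{2N}\le\lambda_2\,\frac{\operatorname{vol}(S)\operatorname{vol}(S^c)}{2N}.\tag{11}$$
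Divide by $2N$ and sum over the parts of a partition. We obtain $\operatorname{mod}(G)\le\max(\lambda_2,0)$. Theorem 1 and the lower bound of [12] give part 1.

Inequality (11) is equivalent to
$$e(S,S^c)\ge(1-\lambda_2)\frac{\operatorname{vol}(S)\operatorname{vol}(S^c)}{2N}.$$
If $|S|\le n/2$, both volumes are at least $m|S|$, and they sum to $2N$. The last fraction is therefore at least $m|S|(1-|S|/2n)\ge\frac34m|S|$. This gives part 2. ∎
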